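\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{The Auslander conjecture outside a short list of Levi factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Auslander's conjecture asserts that a group $\Gamma$ of affine transformations acting properly and cocompactly on $\R^n$ is virtually polycyclic. Soifer and Tomanov proved it when every simple factor of the Zariski closure of $\Gamma$ has real rank at most one. We prove it for simple factors of any rank, in every dimension and with no condition on the unipotent radical, apart from an explicit list: split factors of type $A$, $B_{\rm odd}$, $D_{\rm odd}$, $E_6$ or $G_2$, and complex factors of type $B_{\rm odd}$, acting through one of a few small representations. The same result holds for Tomanov's generalized conjecture. The proof rests on an extension of Margulis's opposite sign lemma in which the Margulis invariant takes values in a nilpotent group.
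\end{abstract}

\maketitle

\section{Introduction}

A hyperbolic isometry $\gamma$ of Minkowski 3-space slides a spacelike line along itself, and its {\em Margulis invariant} $\alpha(\gamma)$ is the signed length of the slide. The invariant is nearly additive: for $\gamma$ and $\eta$ in general position, $\alpha(\eta^n\gamma^m)-n\alpha(\eta)-m\alpha(\gamma)$ stays bounded as $m,n\to+\infty$. Charette and Drumm~\cite{CD} analyzed the bounded term in order to recover a group from its invariants. Margulis~\cite{M1} had used near additivity to construct proper affine actions of free groups, and to show that invariants of opposite signs prevent an action from being proper.

The problem behind this subject concerns compact quotients. A subgroup $\Gamma\subset\Aff(\R^n)$ is {\em crystallographic} if it acts properly discontinuously and cocompactly on $\R^n$. The Auslander conjecture~\cite{Au} predicts that such a group is virtually polycyclic. Define the {\em Levi algebra} $\mf g$ of $\Gamma$ to be a maximal semisimple subalgebra of the Lie algebra of the Zariski closure of $\Gamma$. It acts on $\R^n$ through linear parts, and the conjecture says that $\mf g=0$. Extending work of Fried--Goldman~\cite{FG}, Goldman--Kamishima~\cite{GK} and Grunewald--Margulis~\cite{GrM}, Soifer~\cite{So} and Tomanov~\cite{T1,T2} obtained the following.

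\begin{thm}\label{thm:ST}{\em [Rank one]}~(Soifer, Tomanov)
If every simple ideal of the Levi algebra of a crystallographic group $\Gamma$ has real rank at most one, then $\Gamma$ is virtually polycyclic.
\end{thm}

In higher rank, Abels, Margulis and Soifer settled the cases where the linear part lies in $\mathrm O(n-2,2)$~\cite{AMS2}, and where $n\le 6$~\cite{AMS4}.

We remove the restriction on the rank, except for a list of pairs consisting of a real simple Lie algebra and an irreducible complex module. Call the following modules and their duals {\em exceptional}:
\begin{center}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{lll}
algebra & module & \\ \hline
$\mf{sl}_m(\R)$ & $\C^m$ & $m\ge3$ odd\\
$\mf{sl}_m(\R)$ & $\Lambda^2\C^m$ & $m\ge4$\\
$\mf{so}(p+1,p)$, $\mf{so}_{2p+1}(\C)$ & $\C^{2p+1}$ & $p\ge3$ odd\\
$\mf{so}(p,p)$ & $\C^{2p}$ & $p\ge5$ odd\\
split $\mf e_6$ & $\C^{27}$ & \\
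split $\mf g_2$ & $\C^{7}$ &
\end{tabular}
\end{center}

\begin{thm}\label{thm:Main}{\em [Arbitrary rank]}~
Let $\Gamma\subset\Aff(\R^n)$ be crystallographic, with Levi algebra $\mf g$. Suppose that $\R^n\otimes\C$ contains no exceptional module for any simple ideal of $\mf g$. Then $\Gamma$ is virtually polycyclic.
\end{thm}

Nothing is assumed about the radical of the Zariski closure. Simple ideals absent from the first column may occur in any number and in any representation. Among these are all algebras of Hermitian type, all algebras that are neither split nor complex, $\mf{sl}_m(\C)$, and all forms of $C_m$, $F_4$, $E_7$ and $E_8$. We also prove the theorem for Tomanov's generalization of the conjecture~\cite{T2}; see Theorem~\ref{thm:Hom}.

The hypothesis concerns the Zariski closure itself, and not a group containing it. It can nevertheless be checked on some ambient groups.

\begin{cor}\label{cor:U}
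A crystallographic group with linear part in $\mathrm U(p,2)$ or $\mathrm{Sp}(p,2)$ is virtually polycyclic.
\end{cor}

Most of the work goes into a statement in which compactness plays no role. Let $w_0$ be the longest element of the restricted Weyl group of $\mf g$. Let $\mf a^s$ be its $(-1)$-eigenspace in a Cartan subspace $\mf a$, and let $\mf m$ be the compact part of the centralizer of $\mf a$. A $\mf g$-module is {\em even} if $w_0$ fixes every vector annihilated by $\mf m+\mf a^s$ (Definition~\ref{def:even}).

\begin{thm}\label{thm:Proper}{\em [Proper actions]}~
Let $\Gamma\subset\Aff(\R^n)$ act properly discontinuously. If $\R^n$ is an even module for the Levi algebra of $\Gamma$, then $\Gamma$ is virtually polycyclic.
\end{thm}

The role of $w_0$ was identified by Smilga~\cite{Sm1}, who proved statements of this kind for a class of irreducible semisimple linear parts~\cite{Sm2}. The standard representations of orthogonal groups are treated in \cite{AMS1,AMS3}, and two special configurations with a unipotent radical in \cite[Propositions 2.9 and 2.10]{AMS4}.

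We do not prove the full conjecture. The exceptional modules are too small for our use of cocompactness, and properness alone cannot dispose of all of them: for odd $p$ there are proper actions with linear part Zariski dense in $\mathrm{SO}(p+1,p)$~\cite{AMS1}.

Here is how the proof runs. We first divide by the solvable radical of $\Gamma$. A count of dimensions, in the tradition of~\cite{FG}, then yields a normal subgroup which projects trivially or densely to every simple factor whose action is not even.

Next we construct long words in this subgroup whose contraction is as symmetric under $w_0$ as possible. Such a word has a neutral part in a nilpotent group $N$, which replaces the translation along the invariant line.

We then show that the asymptotic directions of these neutral parts span $N/[N,N]$. Inverting a word reverses its direction, up to the action of $w_0$.

Finally we pass to a scaling limit of $N$. There evenness allows any displacement to be cancelled, one layer of the central series at a time. Performing the cancellation with actual words contradicts properness.

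\section{Preliminaries}

An {\em algebraic group} is the group of real points of a linear algebraic group defined over $\R$. For such groups, ``connected'' and ``simply connected'' have their algebraic meaning. A simply connected semisimple group is also connected in the usual topology. The identity is denoted by $1$.

\subsection{Affine homogeneous spaces}\label{ss:hom}

An algebraic group has a Levi decomposition $H=G\ltimes U$, with $G$ reductive and $U$ unipotent, and every reductive subgroup is conjugate into $G$. An {\em affine homogeneous space} is a quotient $X=H/S$ by an algebraic subgroup $S\supset G$. Then $S=G\ltimes U_0$ for a connected subgroup $U_0\subset U$, and $X=U/U_0$ is diffeomorphic to a Euclidean space. We write $o$ for the base point, and call the $G$-module $\mf u/\mf u_0$ the {\em tangent module}. The basic example is $\R^n=\Aff(\R^n)/\mathrm{GL}_n(\R)$.

If $H'=G'\ltimes U'$ is an algebraic subgroup of $H$, then $G'$ fixes some $x\in X$. The orbit $H'x=U'x$ is closed, as are all orbits of unipotent groups on affine varieties. It is an affine homogeneous space of $H'$, whose tangent module is a submodule of $T_xX$.

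\subsection{Loxodromic elements}\label{ss:lox}

Let $G$ be a simply connected semisimple group. Fix a maximal compact subgroup $K$, a compatible Cartan subspace $\mf a$, and a Weyl chamber. The centralizer of $A=\exp\mf a$ is $M\times A$, with $M\subset K$. Let $M^0$ be the identity component of $M$ in the usual topology. Write
\begin{equation*}
\mf a=\mf a^s\oplus\mf a^f,\qquad A=A^s\times A^f,
\end{equation*}
where $w_0=-1$ on $\mf a^s$ and $w_0=1$ on $\mf a^f$. The subspace $\mf a^s$ meets the open chamber. The Cartan and Jordan projections $\mu,\lambda:G\to\mf a$ satisfy $\mu(g^{-1})=-w_0\mu(g)$ and $\lambda(g^{-1})=-w_0\lambda(g)$.

We use the following standard facts~\cite{BQ}. There are absolutely irreducible proximal representations $\rho_1,\dots,\rho_r$, each non-trivial on just one simple ideal, whose highest weights $\varpi_i$ are positive multiples of the fundamental restricted weights. For suitable norms, $\log\|\rho_i(g)\|=\varpi_i(\mu(g))$, and the logarithm of the spectral radius of $\rho_i(g)$ is $\varpi_i(\lambda(g))$.

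A sequence $(g_n)$ is {\em regular} if every simple root tends to infinity on $\mu(g_n)$. Equivalently, for each $i$, all limits of $\rho_i(g_n)/\|\rho_i(g_n)\|$ have rank one. The inverses of a regular sequence form a regular sequence. An element $g$ is {\em loxodromic} if $\lambda(g)$ is in the open chamber. Its powers then form a regular sequence, and $\mu(g^k)=k\lambda(g)+O(1)$.

\begin{thm}\label{thm:Benoist}{\em [Limit cone]}~(Benoist~\cite{B})
Let $\Gamma$ be Zariski dense in a non-compact semisimple group. The closure of the union of the rays $\R_{\ge0}\lambda(g)$, for $g\in\Gamma$ loxodromic, has non-empty interior in $\mf a$.
\end{thm}

A non-zero matrix coefficient of $\rho_i$ is non-zero on a Zariski open set. Hence finitely many vectors and covectors can be put in general position by an element of a Zariski dense subgroup. This is what we mean by a {\em generic conjugate}.

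\subsection{Even modules}

\begin{defn}\label{def:even}
A real or complex $\mf g$-module is {\em even} if every representative of $w_0$ in $G$ fixes every vector annihilated by $\mf m+\mf a^s$.
\end{defn}

A real module is even exactly when all irreducible constituents of its complexification are. A module which is even for each simple ideal of $\mf g$ is even for $\mf g$. Every module of a compact algebra is even. The module $\R^{2,1}$ of $\mf{so}(2,1)$ is not even, and this is why $\alpha(\gamma^{-1})$ equals $\alpha(\gamma)$ rather than $-\alpha(\gamma)$.

Let $\mf g$ be simple, and put $d(\mf g)=\dim G/K$. For an irreducible complex module $E$, put $\nu(E)=2\dim_\C E$ if $\mf g$ is a complex algebra acting holomorphically or antiholomorphically, and $\nu(E)=\dim_\C E$ otherwise.

\begin{lemma}\label{lem:list}{\em [Small modules]}~
Suppose that $E$ is not even, and that neither $E$ nor its complex conjugate is exceptional. Then $\nu(E)\ge d(\mf g)$, with equality only if $\mf g$ is the complex algebra of type $G_2$.
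\end{lemma}

\begin{proof}
Up to automorphisms, the non-trivial irreducible modules of a complex simple Lie algebra whose dimension is less than that of the algebra are as follows~\cite{AVE}:
\begin{itemize}
\item the standard modules of the classical algebras;
\item $\Lambda^2$ and $S^2$ for $\mf{sl}_m$ with $m\ge3$, and $\Lambda^3$ for $m=6,7,8$;
\item the primitive part $\Lambda^2_0$ for $\mf{sp}_{2m}$ with $m\ge 3$, and $\Lambda^3_0$ for $m=3$;
\item the spin or half-spin modules of $\mf{so}_m$ for $7\le m\le14$;
\item the modules of dimensions $7$, $26$, $27$, $56$ for $G_2$, $F_4$, $E_6$, $E_7$.
\end{itemize}
Four of these have a zero weight: the standard module for $B_q$ with $q\ge2$, the module $\Lambda^2_0$ of dimension $2m^2-m-1$, and the modules of dimensions $7$ and $26$. On the zero weight space of the first, the longest element of the Weyl group acts by $(-1)^q$. On that of the last it acts trivially, because it is central and the Weyl group acts through the symmetric group $S_3$.

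Assume that $E$ is not even and that $\nu(E)\le d(\mf g)$.

Suppose first that $\mf g$ is complex, so that $d(\mf g)=\dim_\C\mf g$. The square of the dimension of a non-trivial module exceeds $\dim_\C\mf g$, so $E$ is holomorphic or antiholomorphic. Since $\mf m=i\mf a$, a vector annihilated by $\mf m$ has weight zero. Now $2(2m^2-m-1)>\dim\mf{sp}_{2m}$ for $m\ge3$. What remains is $B_q$ with $q$ odd, which is exceptional, and $G_2$, for which $\nu(E)=14=d(\mf g)$.

If $\mf g$ is not complex, then $\dim E<\dim\mf g$ and $E$ is in the list. Suppose that $\mf a^f=0$. Then $E$ has a zero weight. For $\mf{so}(p,q)$ with $p\ge q+3$, no non-zero vector of the standard module is annihilated by $\mf m+\mf a$. For $p=q+1$ the module is even unless $q$ is odd. The real forms of $\mf{sp}_{2m}$ have $d\le m^2+m<2m^2-m-1$. The non-split non-compact form of $F_4$ has $d=16<26$. Only exceptional modules remain.

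Suppose finally that $\mf a^f\ne0$. Then $\mf g$ is $\mf{sl}_m(\R)$ or $\mf{sl}_m(\mathbb H)$ with $m\ge3$, $\mf{so}(p,p)$ with $p\ge5$ odd, split $\mf e_6$, or $\mf e_{6(-26)}$. The last has $d=26<27$. For $\mf{sl}_m(\mathbb H)$ we have $d=2m^2-m-1$. This leaves only the standard module and its dual, in which $\mf m$ annihilates no non-zero vector. In the split cases, $E$ must have a weight fixed by $w_0$. For $\mf{sl}_m(\R)$ we have $d=(m^2+m-2)/2$, which excludes $S^2$, and $\Lambda^3$ for $m=7,8$. There is no fixed weight in $\Lambda^3\C^6$, in $\C^m$ for even $m$, or in the half-spin modules of $\mf{so}(p,p)$. Again only exceptional modules remain.
\end{proof}

\section{Step one: Reduction to a question of properness}

Dividing by the radical of $\Gamma$ takes us out of the class of affine actions. We therefore prove Theorem~\ref{thm:Main} in the following form.

\begin{thm}\label{thm:Hom}{\em [Homogeneous version]}~
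Let $\Gamma\subset H$ act properly discontinuously and cocompactly on an affine homogeneous space $X$ of $H$. Let $x$ be a fixed point of a maximal reductive subgroup of the Zariski closure of $\Gamma$, and let $\mf g$ be the semisimple part of its Lie algebra. If $T_xX\otimes\C$ contains no exceptional module for any simple ideal of $\mf g$, then $\Gamma$ is virtually solvable.
\end{thm}

A discrete virtually solvable linear group is virtually polycyclic~\cite{R}. By \S\ref{ss:hom}, after passing to a subgroup of finite index we may assume that $H$ is connected, that $\Gamma$ is Zariski dense, and that $x=o$.

Let $\pi:H\to\bar G$ be the projection to the adjoint group of $\mf g$. Its kernel is solvable. Since $\Gamma$ is discrete, a theorem of Auslander \cite[Theorem 8.24]{R} says that the closure of $\pi(\Gamma)$ has a solvable Lie algebra. This algebra is an ideal, by Zariski density, so $\pi(\Gamma)$ is discrete.

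Let $D$ be the identity component of the Zariski closure of $\Gamma\cap\ker\pi$, and put $\Delta=\Gamma\cap D$. Then $D$ is normal in $H$, and $\Gamma/\Delta\to\pi(\Gamma)$ has finite kernel. The next reduction is standard (compare \cite{T2,DP}).

\begin{lemma}\label{lem:radical}
The group $\Gamma/\Delta$ acts properly discontinuously and cocompactly on the affine homogeneous space $X'=H/DS$.
\end{lemma}

\begin{proof}
Being normal and solvable, $D$ is the semidirect product of a torus $T\subset G$ with $D\cap U$. In particular $DS$ is algebraic. A Zariski dense subgroup of a unipotent group is cocompact. Apply this to $[\Delta,\Delta]\subset[D,D]$, and to the image of $\Delta$ in the vector group $D/T[D,D]$. Since $T[D,D]$ is normal in $H$, we obtain a compact set $B_0\subset D$ such that $D=\Delta B_0T'$ for every conjugate $T'$ of $T$.

Each point of $X$ is fixed by such a conjugate. Hence $DB=\Delta B_0B$ for every compact $B\subset X$. If $\gamma DB$ meets $DB$, then some element of $\gamma\Delta$ fails to move $B_0B$ off itself, and this happens for finitely many cosets. Cocompactness is clear.
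\end{proof}

The rest of the paper is devoted to the following statement. It does not require $\Gamma$ to be discrete.

\begin{thm}\label{thm:Tech}{\em [Technical version]}~
Let $H=(G'\times G'')\ltimes U$, where $U$ is unipotent and $G'$, $G''$ are simply connected and semisimple. Suppose that $G'$ is not compact, and that $G''$ is trivial or has no compact factor. Let $X$ be an affine homogeneous space of $H$ whose tangent module is even for $\mf g'$. Let $\Gamma\subset H$ be a Zariski dense subgroup whose projection to $G''$ is dense in the usual topology.

Then there are a compact set $B\subset X$ and elements $\gamma_n\in\Gamma$, with unbounded projections to $G'$, such that $\gamma_nB\cap B\ne\emptyset$.
\end{thm}

Its proof is completed in Section~\ref{sec:cancel}. We first deduce the other results.

\begin{proof}[Proof of Theorem~\ref{thm:Proper}]
We may assume that the Zariski closure of $\Gamma$ is connected. If $\Gamma$ is not virtually solvable, then $\pi(\Gamma)$ is infinite and discrete, so $\mf g$ is not compact. The Zariski closure of $[\Gamma,\Gamma]$ has a semisimple Levi subgroup with Lie algebra $\mf g$. Replace this Levi subgroup by its simply connected cover, $[\Gamma,\Gamma]$ by its preimage, and $\R^n$ by the orbit described in \S\ref{ss:hom}. Theorem~\ref{thm:Tech}, with $G''$ trivial, contradicts properness.
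\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Hom}]
Let $V$ be the tangent module of $X'$. Let $\mf g_i$, $i\in I$, be the simple ideals for which $V$ is not even. None of them is compact. Let $G_I$ be the corresponding factor of $\bar G$. We claim that $\Gamma/\Delta\to G_I$ has discrete image and finite kernel.

Suppose not. The Lie algebra $\mf g''$ of the closure of the image is an ideal. Let $\Gamma_1\subset\Gamma$ be the preimage of the identity component of this closure. Then $\Gamma_1$ is normal in $\Gamma$, and $\pi(\Gamma_1)$ is infinite. The Zariski closure of $\pi(\Gamma_1)$ has Lie algebra $\mf g'\oplus\mf g''$, where $\mf g'$ is a sum of simple ideals not indexed by $I$. So $V$ is even for $\mf g'$. The algebra $\mf g'$ is not compact, for otherwise the discrete group $\pi(\Gamma_1)$ would project to $G_I$ discretely and with finite kernel.

Pass to a subgroup of finite index in $\Gamma_1$ with connected Zariski closure, and then to its commutator subgroup. The resulting group still has dense projection to the connected Lie group with Lie algebra $\mf g''$. Its Zariski closure is normal in $H$, and has a semisimple Levi subgroup contained in $G$, with Lie algebra $\mf g'\oplus\mf g''$. Lift to the simply connected cover as before, and apply Theorem~\ref{thm:Tech} to the orbit of the base point in $X'$. This contradicts Lemma~\ref{lem:radical} and proves the claim.

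The finitely generated linear group $\Gamma/\Delta$ is virtually torsion-free. Its virtual cohomological dimension is $\dim V$, by Lemma~\ref{lem:radical}. By the claim it acts properly on the symmetric space of $G_I$. Therefore
\begin{equation}\label{eq:upper}
\dim V\le\sum_{i\in I}d(\mf g_i),
\end{equation}
and equality forces its image to be a cocompact lattice in $G_I$.

For each $i\in I$, choose an irreducible $\mf g_i$-submodule $E_i\subset V\otimes\C$ which is not even. Its complex conjugate occurs as well. An irreducible module of a semisimple complex algebra is a tensor product over the simple ideals, and a product of integers greater than $1$ is at least their sum. It follows that
\begin{equation}\label{eq:lower}
\dim V\ge\sum_{i\in I}\nu(E_i).
\end{equation}
(When $\nu(E_i)=2\dim E_i$, the modules $E_i$ and $\bar E_i$ belong to different simple ideals of $\mf g\otimes\C$, and both are counted.)

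If $I$ is empty, the claim says that $\Gamma/\Delta$ is finite. Otherwise \eqref{eq:upper}, \eqref{eq:lower} and Lemma~\ref{lem:list} show that $\Gamma/\Delta$ is virtually a cocompact lattice in a product of complex groups of type $G_2$. By Margulis \cite[Chapter IX, \S6]{M2}, the image of any linear representation of such a lattice has semisimple Zariski closure. Thus $H/D$ is semisimple and $X'$ is a point, so again $\Gamma/\Delta$ is finite. Since $\Delta$ is solvable, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:U}]
Every algebra in the table contains $\mf{sl}_3(\R)$, and $\mf u(p,2)\subset\mf{sp}(p,2)$. So it is enough to see that $\mf{sl}_3(\R)$ does not embed in $\mf{sp}(p,2)$. A non-trivial self-dual module of $\mf{sl}_3(\R)$ has at least six distinct non-zero weights, so a generic diagonal element has three distinct positive eigenvalues on it. An $\R$-diagonalizable element of $\mf{sp}(p,2)$ has at most two on $\mathbb H^{p+2}$.
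\end{proof}

\section{Step two: Straight sequences and their holonomy}

From now on we work under the hypotheses of Theorem~\ref{thm:Tech}. The notation of \S\ref{ss:lox} refers to $G'$, and is applied to elements of $H$ through their projections to $G'$. Fix a representative $\sigma\in K$ of $w_0$, so that $\sigma^2\in M$. We are free to conjugate $\Gamma$ in $H$.

\subsection{Products}

Following Smilga~\cite{Sm1}, we use a generic symmetric direction. For $e\in\mf a^s$, let $\gap(e)$ be the least value of $|\xi(e)|$, where $\xi$ runs over the weights of $\mf a$ in $\mf h$ that do not vanish identically on $\mf a^s$. Call $e$ {\em generic} if it lies in the open chamber and $\gap(e)>0$.

A generic $e$ splits $\mf h$ as $\mf h^-\oplus\mf z\oplus\mf h^+$, according to the sign of the eigenvalues of $\operatorname{ad}e$. Only finitely many splittings arise. Put $H^\pm=\exp\mf h^\pm$. The centralizer of $e$ is
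\begin{equation*}
Z=A^s\times(L\ltimes N),\qquad L=M\times A^f\times G'',
\end{equation*}
where $N$ is the centralizer of $A^s$ in $U$. The element $\sigma$ normalizes $Z$, centralizes $A^f\times G''$, and interchanges $H^+$ and $H^-$.

Multiplication is an isomorphism of varieties from $H^-\times Z\times H^+$ onto a Zariski open set $\Omega\subset H$ \cite[Proposition 2.1.8]{CGP}. This set is the preimage of the big cell of $G'$, so it is the locus where one polynomial $\Pi$ does not vanish. For $x\in\Omega$ we write
\begin{equation*}
x=x^-x^0x^+,\qquad x^0=a(x)\,l(x)\,u(x),
\end{equation*}
with $x^\pm\in H^\pm$, $a(x)\in A^s$, $l(x)\in L$ and $u(x)\in N$. We call $l(x)$ the {\em holonomy} of $x$. Its $G''$-component is that of $x$. Let $\theta(x)\in\mf a^f$ be the logarithm of its $A^f$-component. The contraction of $x$ is measured by
\begin{equation*}
\kappa(x)=\max\left(\|\Ad(x^0)|_{\mf h^-}\|,\ \|\Ad(x^0)^{-1}|_{\mf h^+}\|\right).
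\end{equation*}
If $x,y\in\Omega$ and $w=x^+y^-\in\Omega$, then $xy\in\Omega$ and
\begin{equation}\label{eq:product}
\begin{gathered}
(xy)^0=x^0w^0y^0,\\
(xy)^-=x^-\cdot x^0w^-(x^0)^{-1},\qquad (xy)^+=(y^0)^{-1}w^+y^0\cdot y^+.
\end{gathered}
\end{equation}

\begin{defn}
A sequence $(x_n)$ in $H$ is {\em straight} if it eventually lies in $\Omega$, with $x_n^\pm\to1$ and $\kappa(x_n)\to0$.
\end{defn}

\begin{lemma}\label{lem:product}{\em [Properties of straight sequences]}~
Let $(x_n)$ and $(y_n)$ be straight.
\begin{enumerate}
\item Let $b_n\in\Omega$, with $b_n^\pm$ and $\kappa(b_n)$ bounded. Then $(x_nb_ny_n)$ is straight, and $(x_nb_ny_n)^0=x_n^0\,c_n\,b_n^0\,c_n'\,y_n^0$ with $c_n,c_n'\to1$ in $Z$.
\item The sequence $(\sigma x_n^{-1}\sigma^{-1})$ is straight, with middle factor $\sigma(x_n^0)^{-1}\sigma^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $w=b_n^+y_n^-$, the factors $w^-$ and $w^0$ tend to $1$ and $w^+$ is bounded. By \eqref{eq:product}, $(b_ny_n)^-$ is bounded, $(b_ny_n)^+\to1$ and $\kappa(b_ny_n)\to0$. Now apply \eqref{eq:product} to $x_n$ and $b_ny_n$. This time $w^0$ and $w^+$ tend to $1$ and $w^-$ is bounded, which gives (1). Item (2) is immediate.
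\end{proof}

Call $f\in\Gamma$ a {\em turn} if $f\sigma^{-1}$ and $\sigma f$ lie in $\Omega$. This is a non-empty Zariski open condition. If $f,f'$ are turns and $(x_n)$, $(y_n)$, $(z_n)$ are straight, then so is
\begin{equation}\label{eq:turn}
x_nf'y_n^{-1}fz_n=x_n\,(f'\sigma^{-1})\,(\sigma y_n^{-1}\sigma^{-1})\,(\sigma f)\,z_n,
\end{equation}
and Lemma~\ref{lem:product} gives its middle factor. We have $\sigma f^{-1}=\sigma(\sigma f)^{-1}\sigma^{-1}\cdot\sigma^2$ and $f^{-1}\sigma^{-1}=\sigma^{-2}\cdot\sigma(f\sigma^{-1})^{-1}\sigma^{-1}$. Hence the inverse of a turn is a turn, and
\begin{equation}\label{eq:thetaturn}
\theta(\sigma f^{-1})=-\theta(\sigma f),\qquad\theta(f^{-1}\sigma^{-1})=-\theta(f\sigma^{-1}).
\end{equation}

\begin{lemma}\label{lem:theta}
Each coordinate of $\theta$ is a linear combination of logarithms of absolute values of polynomials on $H$. If a subgroup $\Lambda\subset H$ has Zariski dense projection to $G'$, then $\theta(\Lambda\cap\Omega)$ spans $\mf a^f$.
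\end{lemma}

\begin{proof}
The number $\varpi_i(\log a(x)+\theta(x))$ is the logarithm of the absolute value of the highest weight matrix coefficient of $\rho_i(x)$. This gives the first assertion. It also shows that a generic conjugate $g$ of a loxodromic element of $\Lambda$ satisfies $g^k\in\Omega$ and $\log a(g^k)+\theta(g^k)=k\lambda(g)+O(1)$ for large $k$. Apply Theorem~\ref{thm:Benoist}.
\end{proof}

\subsection{Bounded holonomy}

We need a straight sequence in $\Gamma$ whose holonomy stays bounded. The difficulty is to contract in $G'$ while staying put in $G''$. Fix a left-invariant Riemannian metric on $G''$. Let $\Gamma(\eps)$ be the set of elements of $\Gamma$ whose $G''$-component is within $\eps$ of $1$. Call a sequence in $\Gamma$ {\em small} if its $G''$-components tend to $1$.

\begin{lemma}\label{lem:small}
Each $\Gamma(\eps)$ is Zariski dense in $H$, and there is a small regular sequence.
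\end{lemma}

\begin{proof}
As $\eps$ decreases, the Zariski closures of the sets $\Gamma(\eps)$ stabilize, and their common value is a subgroup. Since $G''$ is connected and the projection of $\Gamma$ is dense, each $\Gamma(\eps)$ generates $\Gamma$. So this subgroup is $H$.

For the second assertion we study limits of normalized matrices, in the manner of~\cite{GoM}. Fix $\rho=\rho_i$, acting on $W$. Let $\mc T\subset\End W$ be the set of limits of sequences $c_n\rho(\gamma_n)$, with $c_n\in\R$ and $(\gamma_n)$ small. It is closed, stable under products, and normalized by $\Gamma$. We claim that it spans $\End W$.

Its complex span $\mc A$ is a unital algebra normalized by $G'$. By irreducibility and the connectedness of $G'$, the radical of $\mc A$ is zero and its center consists of scalars. So $\mc A$ is a matrix algebra. As its derivations are inner, $W\otimes\C=W_1\otimes W_2$ as a $\mf g'$-module, with $\mc A=\End W_1$. By irreducibility, each simple ideal of $\mf g'\otimes\C$ acts trivially on $W_1$ or on $W_2$. The ideals acting non-trivially on $W\otimes\C$ form a single ideal or a conjugate pair, and $\mc A$ is stable under complex conjugation. Therefore $\mc A$ is $\C$ or $\End(W\otimes\C)$.

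If $\mc A=\C$, then every small sequence tends to $1$ in $\mathrm{PGL}(W)$. The closure of the image of $\Gamma$ in $G''\times\mathrm{PGL}(W)$ is then the graph of a continuous homomorphism on $G''$. Its Lie algebra is normalized by $\Gamma$, hence by $G''\times1$, so the homomorphism is trivial. This is absurd, since $\rho(\Gamma)$ is not scalar. The claim follows.

Let $g\in\Gamma$ be loxodromic, and let $P_\pm$ be rank one limits of multiples of $\rho(g^{\pm k})$. By the claim, $P_+PP_-\ne0$ for some $P\in\mc T$. This product lies in $\mc T$ and has rank one.

We thus have, for each $i$, a small sequence with a limit of rank one in $\rho_i$. Pass to subsequences so that all $r$ sequences converge projectively in every $\rho_j$. A product of generic conjugates of these sequences has a non-zero normalized limit in every $\rho_j$, necessarily of rank one. This product is small and regular.
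\end{proof}

\begin{lemma}\label{lem:h}
There is a constant $C_0$ with the following property. For every $R>0$ there are $h\in\Gamma(1)$ and a generic $e$ such that $\gap(e)\ge R$ and $\|\lambda(h)-e\|\le C_0$.
\end{lemma}

\begin{proof}
Let $(\omega_n)$ be small and regular, and put $e_n=\mu(\omega_n)+\mu(\omega_n^{-1})\in\mf a^s$. Pass to a subsequence so that each $\rho_i(\omega_n^{\pm1})$ converges projectively, and each weight of $\mf h$ is either bounded on $(e_n)$ or tends to $\pm\infty$. By Theorem~\ref{thm:Benoist} there is a loxodromic $g\in\Gamma$ for which $e_*=\lambda(g)+\lambda(g^{-1})$ is generic. Consider
\begin{equation*}
h=\omega_ng^k\omega_n^{-1}g^{-k}.
\end{equation*}
In each $\rho_i$ the four factors converge projectively to maps of rank one. After replacing $g$ by a generic conjugate, the product of these maps has non-zero trace. The spectral radius of $\rho_i(h)$ is then comparable to the product of the norms of the four factors. Thus $\lambda(h)=e_n+ke_*+O(1)$, uniformly for large $n$ and $k$. Put $e=e_n+ke_*$, and choose first $k$ and then $n$ large.
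\end{proof}

\begin{prop}\label{prop:exist}
After conjugating $\Gamma$, we can choose a generic $e$ such that $\Gamma$ contains a straight sequence with bounded holonomy, and an element $h\in Z$ with $\kappa(h^n)\to0$.
\end{prop}

\begin{proof}
Fix an embedding of $H$ in a general linear group, and write $|x|=\max(\|x\|,\|x^{-1}\|)$. By density there is a finite symmetric set $F\subset\Gamma$ such that the ball of radius $2$ in $G''$ is covered by the $F$-translates of the unit ball. The ball of radius $n$ is then covered by the translates under words of length at most $n$.

Take $h$ and $e$ from Lemma~\ref{lem:h}, with $R$ to be chosen. There are words $f_n,f_n'$ of length at most $n$ in $F$ such that $h^nf_n$ and $f_n'h^n$ have bounded $G''$-components. Call a sequence {\em moderate} if $|x_n|=O(\exp(Cn))$, where the exponent $C$ does not depend on $R$. This notion is unaffected by conjugation, and $(f_n)$, $(f_n')$ are moderate.

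Conjugate $\Gamma$ so that the hyperbolic Jordan component of $h$ is $\exp(e+b)$, where $b$ lies in a Cartan subspace of $\mf g'\oplus\mf g''$ containing $\mf a$. The vector $b$ is bounded independently of $R$. For large $R$ the centralizer of $e+b$ lies in $Z$. So $h\in Z$, and $h=\exp(e)h'$ with $(h'^n)$ moderate. In particular $\kappa(h^n)\to0$ for large $R$.

The two-sided translates of $\Pi$ span a finite-dimensional space of polynomials. By Zariski density, restriction to some finite set $F'\subset\Gamma$ is injective on this space. Hence
\begin{equation*}
\max_{s\in F'}|\Pi(xsy)|\ge c\,(|x||y|)^{-C}\qquad(x,y\in H),
\end{equation*}
where $c>0$, and $C$ depends only on $H$. So we can choose $s_n\in F'$ such that $m_n=h'^nf_ns_nf_n'h'^n$ lies in $\Omega$ and has moderate factors $m_n^-$, $m_n^0$, $m_n^+$. For $R$ large enough it follows that
\begin{equation*}
\gamma_n=h^nf_ns_nf_n'h^n=\exp(ne)\,m_n\exp(ne)
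\end{equation*}
is straight. Its $G''$-components are bounded.

Let $f$ be a turn. By \eqref{eq:turn}, the sequence $\gamma_nf\gamma_n^{-2}f\gamma_n$ is straight. Its $G''$-components are bounded, and so are its values of $\theta$, since the contributions of $\gamma_n$ cancel. As $M$ is compact, its holonomy is bounded.
\end{proof}

Fix $e$ and $h$ as in the proposition. Let $Q\subset L$ be the set of limits of $l(\gamma_n)$, over all straight sequences in $\Gamma$. It is a non-empty semigroup by Lemma~\ref{lem:product}, and it is closed by a diagonal argument. The following is an analogue of the density theorems of Guivarc'h--Raugi~\cite{GR}.

\begin{prop}\label{prop:Q}{\em [The holonomy group]}~
The set $Q$ is a closed subgroup of $L$ containing $l(\Gamma\cap\Omega)$ and $G''$. The group $A^sQ$ is Zariski dense in $A^sL$, and the closure of the projection of $Q$ to $M$ contains $M^0$.
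\end{prop}

\begin{proof}
The image $\bar Q$ of $Q$ in $A^f\times G''$ is closed. Let $(\gamma_n)$ be straight with $l(\gamma_n)\to q$. By Lemma~\ref{lem:small} there is a turn $f\in\Gamma(\eps)$. The sequence
\begin{equation*}
\gamma_nf\gamma_n^{-3}f\gamma_n^2f^{-1}\gamma_n^{-3}f^{-1}\gamma_n
\end{equation*}
is straight. By \eqref{eq:thetaturn}, its limiting holonomy has the same $A^f$-component as $q^{-2}$. The $G''$-component of this holonomy tends to that of $q^{-2}$ as $\eps\to0$. So $\bar Q$ contains $\bar q^{-2}$, hence $\bar q^{-1}$. Thus $qq'\in M$ for some $q'\in Q$. A closed subsemigroup of a compact group is a group, so $q^{-1}=q'(qq')^{-1}\in Q$.

In particular, some straight sequence $(\eta_n)$ has $l(\eta_n)\to1$. For $\gamma\in\Gamma\cap\Omega$, the sequence $(\eta_n\gamma\eta_n)$ shows that $l(\gamma)\in Q$. The elements $\gamma^0$ are Zariski dense in $Z$, so $A^sQ$ is Zariski dense in $A^sL$. Compact linear groups are algebraic, so a comparison of dimensions gives the assertion about $M^0$.

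The set $\Gamma\cap\Omega$ generates $\Gamma$, so $Q$ projects densely to $G''$. The closure of $[Q,Q]$ lies in $M\times G''$, and therefore projects onto $G''$. By Levi's theorem, its Lie algebra contains the graph of a homomorphism $\mf g''\to\mf m$. This homomorphism is zero, because $\mf g''$ has no compact factor. Hence $G''\subset Q$.
\end{proof}

A straight sequence in $\Gamma$ will be called {\em neutral} if its holonomy tends to $1$.

\section{Step three: The cone of Margulis invariants}

Put $\mf n_1=\mf n/[\mf n,\mf n]$. For $x\in\Omega$, let $\alpha(x)\in\mf n_1$ be the class of $\log u(x)$. On $Z$ it is a cocycle:
\begin{equation}\label{eq:cocycle}
\alpha(zz')=l(z')^{-1}\alpha(z)+\alpha(z').
\end{equation}
When $X$ is Minkowski 3-space and $z\in Z$ contracts $\mf h^-$, $\alpha(z)$ is the Margulis invariant. Lemma~\ref{lem:product} and \eqref{eq:cocycle} together take the place of the asymptotic formula for $\alpha(\eta^n\gamma^m)$ in~\cite{CD}.

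Let $\mc C\subset\mf n_1$ be the set of limits of sequences $t_n\alpha(\gamma_n)$, where $t_n>0$ tends to $0$ and $(\gamma_n)$ is a straight sequence in $\Gamma$ with bounded holonomy. It is stable under positive scalars. Given $(t_n)$, any straight sequence $(\eta_n)$ can be made to satisfy $t_n\alpha(\eta_n)\to0$ by repeating its terms. We then call it {\em slow}.

\begin{lemma}\label{lem:sym}{\em [Symmetries of $\mc C$]}~
Every element of $\mc C$ comes from a neutral sequence. The set $\mc C$ is invariant under $Q$, and $-\tau\mc C\subset\mc C$ for some representative $\tau\in G'$ of $w_0$.
\end{lemma}

\begin{proof}
Let $t_n\alpha(\gamma_n)\to Y$ and $l(\gamma_n)\to q$. Let $(\eta_n)$ and $(\eta_n')$ be slow, with holonomies tending to $q_1$ and $q_2$. By Lemma~\ref{lem:product} and \eqref{eq:cocycle}, the sequence $\eta_n'\gamma_n\eta_n$ has limiting holonomy $q_2qq_1$, and $t_n\alpha(\eta_n'\gamma_n\eta_n)\to q_1^{-1}Y$. Since $q_1,q_2\in Q$ are arbitrary, the first two assertions follow.

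Now let $(\gamma_n)$ be neutral, let $(\eta_n)$ be neutral and slow, and fix a turn $f$. By \eqref{eq:turn},
\begin{equation*}
t_n\alpha(\eta_nf\gamma_n^{-1}f\eta_n)\longrightarrow-\,l(\sigma f)^{-1}\sigma Y.
\end{equation*}
Since $G''\subset Q$, we may take for $\tau$ the $G'$-component of $l(\sigma f)^{-1}\sigma$.
\end{proof}

If an element is used many times in a word, the small errors in its holonomy accumulate. The next lemma corrects them after each use. Give $H^+$ a right-invariant Riemannian metric.

\begin{lemma}\label{lem:step}{\em [Repetition]}~
For every $\eps>0$ there are a constant $C$ and a non-empty set $\mc B\subset\Gamma\cap\Omega$, on which $\beta^-$ and $l(\beta)$ are bounded, with the following property. Let $\gamma$ be a sufficiently late term of a neutral sequence. Then for every $\beta\in\mc B$ there is $\beta'\in\mc B$ such that:
\begin{enumerate}
\item $\kappa(\beta')\le\kappa(\beta)/2$ and $\dist(\beta'^+,\beta^+)\le C\kappa(\beta)$;
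\item $u(\beta')=v\,u(\beta)$, where $v$ lies in a compact subset of $N$ depending only on $\gamma$ and $\eps$;
\item $\|\alpha(v)-q\alpha(\gamma)\|\le C$ for some $q\in L$ whose action on $\mf n_1$ is within $\eps$ of the identity.
\end{enumerate}
\end{lemma}

We call the passage from $\beta$ to $\beta'$ a {\em $\gamma$-step}. By (1), along any infinite succession of steps, $\kappa$ tends to $0$ and the factors $\beta^+$ stay bounded.

\begin{proof}
Choose a compact neighborhood $\mc O$ of $1$ in $L$ such that the inverses of the elements of $\mc O^2$ act on $\mf n_1$ within $\eps$ of the identity. Choose an open neighborhood $\mc O_1$ of $1$ with $\mc O_1^2\subset\mc O$. Measure the size of an element of $H^\pm$ by the norm of its logarithm. Choose $\delta>0$ so that, whenever $x\in H^+$ and $y\in H^-$ have size at most $\delta$, the product $w=xy$ lies in $\Omega$, the factors $w^\pm$ have size at most $1$, $\kappa(w)\le2$, and
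\begin{equation*}
q^{-1}l(w)q\in\mc O_1\qquad\text{for all }q\in\mc O^3.
\end{equation*}
Let $\mc B$ consist of those $\beta\in\Gamma\cap\Omega$ for which $\beta^-$ has size at most $\delta$ and $l(\beta)\in\mc O$.

Call $\gamma\in\Gamma\cap\Omega$ {\em good} if $\gamma^\pm$ have size at most $\delta/2$ and $\kappa(\gamma)\le\kappa_0$. By \eqref{eq:product}, we can fix $\kappa_0\le1/4$ so that the following holds. If $\gamma$ is good and $\beta^-$ has size at most $\delta$, then $(\gamma\beta)^-$ has size at most $\delta$, $\kappa(\gamma\beta)\le\kappa(\beta)/2$, and $\dist((\gamma\beta)^+,\beta^+)=O(\kappa(\beta))$.

Since $Q$ is a group, the inverse of any $q\in Q$ is a limit of holonomies of good elements. By compactness there is a finite set $F$ of good elements such that each $q\in Q\cap\mc O^3$ satisfies $l(f)q\in\mc O_1$ for some $f\in F$.

Let $\gamma$ be good with $l(\gamma)\in\mc O$, and let $\beta\in\mc B$. By Proposition~\ref{prop:Q}, $l(\gamma\beta)\in Q\cap\mc O^3$. Choose $f\in F$ for this element, and put $\beta'=f\gamma\beta$. Then $l(\beta')\in\mc O_1^2$, so $\beta'\in\mc B$, and (1) holds. Moreover $\beta'^0=f^0c'\gamma^0c\,\beta^0$, where $c$ and $c'$ lie in a fixed compact subset of $Z$ and $l(c)\in\mc O_1$. Hence (2) holds with
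\begin{equation*}
v=l(\beta)^{-1}\,u(f^0c'\gamma^0c)\,l(\beta).
\end{equation*}
By \eqref{eq:cocycle}, (3) holds with $q=(l(c)l(\beta))^{-1}$.
\end{proof}

\begin{prop}\label{prop:span}
The set $\mc C$ spans $\mf n_1$.
\end{prop}

\begin{proof}
Suppose not. The span of $\mc C$ is invariant under $A^sQ$, hence under $L$. Let $E\ne0$ be the quotient of $\mf n_1$ by this span, and let $\psi:\Omega\to E$ be the map induced by $\alpha$. We show that $\psi$ is a linear function of $\theta$ on $\Gamma\cap\Omega$, and then that no such relation can hold.

\smallskip\noindent
{\em (a) The map $\psi$ tends to $0$ along every neutral sequence.}
Suppose that it is unbounded along one. Apply Lemma~\ref{lem:step} with $\eps=1/2$, to a late term $\gamma$ with $\|\psi(\gamma)\|>4C$. Let $\beta_k$ be the result of $k$ successive $\gamma$-steps. Then $\alpha(\beta_k)=O(k)$, while $\|\psi(\beta_k)\|\ge Ck-O(1)$. Let $(\eta_k)$ be neutral and slow for $t_k=1/k$. By Lemma~\ref{lem:product}, $(\eta_k\beta_k\eta_k)$ is straight with bounded holonomy. It yields an element of $\mc C$ with non-zero image in $E$, which is impossible.

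So $\psi$ is bounded along neutral sequences. If $\psi(\gamma_n)\to y\ne0$, then $(\gamma_n^m)_n$ is neutral and $\psi(\gamma_n^m)\to my$ for each $m\ge1$. A diagonal sequence would contradict boundedness.

\smallskip\noindent
{\em (b) The group $L$ acts trivially on $E$, and $\psi=\chi\circ\theta$ on $\Gamma\cap\Omega$ for a linear map $\chi:\mf a^f\to E$.}
Let $\zeta:Z\to L\ltimes E$ be the quotient map. Let $(\gamma_n)$ and $(\eta_m)$ be straight sequences in $\Gamma$ with holonomies tending to $q$ and $q^{-1}$. By (a) and Lemma~\ref{lem:product},
\begin{equation*}
\zeta(\eta_m^0)\,\zeta(c_{m,n})\,\zeta(\gamma_n^0)\longrightarrow1\qquad(m,n\to\infty),
\end{equation*}
where $c_{m,n}\to1$. Fixing one large index at a time shows that both outer factors are bounded. It then follows that $\zeta(\gamma_n^0)$ converges, to a limit $s(q)$ depending only on $q$. The map $s:Q\to L\ltimes E$ is a homomorphism, and it is continuous by a diagonal argument. Placing $\gamma\in\Gamma\cap\Omega$ between two neutral sequences gives $s(l(\gamma))=\zeta(\gamma^0)$.

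Through $s$, the group $Q$ acts affinely on $E$. Since the elements $\gamma^0$ are Zariski dense in $Z$, the Zariski closure of this action contains all translations. The normal subgroup $(Q\cap M)\times G''$ has a fixed point, being the product of a compact group and a connected semisimple group. Its fixed set is an affine subspace invariant under $Q$, so it is all of $E$. Thus the action factors through the closed subgroup $\theta(Q)\subset\mf a^f$, and its Zariski closure is abelian. An abelian affine group containing all translations consists of translations. Finally, a continuous homomorphism $\theta(Q)\to E$ extends to a linear map. This proves (b).

Composing with a non-zero linear form, we may assume that $E=\R$. Then $\psi$ is a non-zero regular function on $\Omega$. The function $\varphi=\psi-\chi\circ\theta$ depends only on the middle factor, restricts to a homomorphism on $Z$, and vanishes on $\Gamma\cap\Omega$.

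\smallskip\noindent
{\em (c) For $\gamma\in\Gamma\cap\Omega$, the analytic function $\Phi(Y)=\varphi(\gamma\exp Y)$ vanishes near $0\in\mf h^-$.}
Recall the element $h\in\Gamma\cap Z$. The map $J=\Ad(h)|_{\mf h^-}$ has spectral radius less than $1$. Let $\eta\in\Gamma\cap\Omega$ and $Y=\log\eta^-$. For large $n$, the element $\gamma h^n\eta$ lies in $\Omega$, with middle factor $(\gamma\exp J^nY)^0\,h^n\eta^0$. Therefore $\Phi(J^nY)=0$ for large $n$. The vectors $Y$ obtained in this way are Zariski dense in $\mf h^-$.

Decompose each homogeneous term of the Taylor series of $\Phi$ into generalized eigenvectors for composition with $J$. If $\Phi\ne0$, let $r$ be the largest modulus of an eigenvalue that occurs, and let $\Phi_r$ be the sum of the corresponding components. Only finitely many degrees contribute, so $\Phi_r$ is a non-zero polynomial, and
\begin{equation*}
\Phi(J^nY)=\Phi_r(J^nY)+o(r^n).
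\end{equation*}
Choose $Y$ as above with $\Phi_r(Y)\ne0$. Then $r^{-n}\Phi_r(J^nY)$ is a non-zero linear combination of sequences $n^jz^n$ with $|z|=1$. Such a combination does not tend to $0$. This contradiction proves (c).

\smallskip
By (c), $\psi(\gamma\exp tY)=\chi(\theta(\gamma\exp tY))$ for each $Y\in\mf h^-$ and small $t$. The left side is a rational function of $t$, so its derivative has no residues. By Lemma~\ref{lem:theta}, the derivative of the right side is a linear combination of fractions $1/(t-t_j)$. Hence both derivatives vanish. By Zariski density we obtain $\psi(xy)=\psi(x)$, as an identity of rational functions on $H\times H^-$.

Since $(xx')^0=(xx'^-)^0x'^0$, it follows that $\psi(xx')=\psi(x)+\psi(x')$ as rational functions on $H\times H$. So $\psi$ is regular everywhere and is a homomorphism $H\to\R$. It vanishes on $[\Gamma,\Gamma]$, so $\chi=0$ by (b) and Lemma~\ref{lem:theta}. But then $\psi$ vanishes on the Zariski dense set $\Gamma\cap\Omega$, a contradiction.
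\end{proof}

\section{Step four: Cancellation of the translational parts}\label{sec:cancel}

It remains to find long words $\beta$ for which the point $u(\beta)\,o$ stays bounded. We cannot expect $u(\beta)$ itself to stay bounded, since $\mf n_1$ need not inherit evenness and $\mc C$ may lie in a half-space. So we work on the orbit $No=N/N_0$, where $N_0=N\cap U_0$, and look at it from far away, as in Pansu~\cite{P}.

Let $\mf n=\mf n^{(1)}\supset\mf n^{(2)}\supset\cdots$ be the lower central series. The group generated by $L$ and $\sigma$ acts completely reducibly on $\mf n$, preserving this series and $\mf n_0$. Choose invariant subspaces $\mf s_k$ and $\mf t_k$ such that
\begin{equation*}
\mf n_0\cap\mf n^{(k)}=\mf s_k\oplus(\mf n_0\cap\mf n^{(k+1)}),\qquad
\mf n^{(k)}=\mf s_k\oplus\mf t_k\oplus\mf n^{(k+1)}.
\end{equation*}
We identify $\mf n_1$ with $\mf s_1\oplus\mf t_1$. The space $\mf t=\bigoplus\mf t_k$ embeds equivariantly in the tangent module, and $A^s$ acts trivially on it. By evenness,
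\begin{equation}\label{eq:even}
\tau\text{ fixes every $M^0$-invariant vector of }\mf t.
\end{equation}

Let $\delta_t$ be multiplication by $t^k$ on $\mf s_k\oplus\mf t_k$. The brackets
\begin{equation*}
[Y,Y']_t=\delta_t^{-1}[\delta_tY,\delta_tY']
\end{equation*}
converge as $t\to\infty$, to the bracket of the associated graded algebra. We obtain a continuous family of nilpotent groups $N_t$, $1\le t\le\infty$, on the vector space $\mf n$. For finite $t$, the map $\delta_t^{-1}:N\to N_t$ is an isomorphism. The Lie algebra of $N_\infty$ is generated by $\mf n_1$.

The subspace $\mf n_0=\bigoplus\mf s_k$ is a subalgebra for every $t$. Solving degree by degree, each element of $N_t$ is uniquely $\exp(x)\exp(y)$ with $x\in\mf t$ and $y\in\mf n_0$. Thus $N_t$ acts on $N_t/N_0=\mf t$, by polynomials whose coefficients are continuous in $t\in[1,\infty]$. These actions are compatible with $\delta_t$, $L$ and $\sigma$.

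Let $\mc S\subset N_\infty$ be the semigroup generated by $\exp\mc C$. The next proposition is our form of the opposite sign lemma. The use of a reversing symmetry to obtain controllability is familiar from Sussmann~\cite{Su}.

\begin{prop}\label{prop:trans}
The semigroup $\mc S$ can carry any point of $\mf t$ to any other.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:span}, the rays of $\mc C$ generate the Lie algebra of $N_\infty$. Hence $\mc S$ has non-empty interior, by the accessibility theorem~\cite{K}. By Lemma~\ref{lem:sym}, $\mc S$ is stable under the dilations $\delta_t$, under $Q$, and under $s\mapsto\tau s^{-1}\tau^{-1}$.

The action of $N_\infty$ descends to each quotient $X_k=\mf t_1\oplus\dots\oplus\mf t_k$. We prove transitivity on $X_k$ by induction, starting from the point $X_0$. The action on $X_k$ commutes with the translations by $\mf t_k$, since $\mf t_k$ is central modulo terms of higher degree. So an element of $\mc S$ which fixes the origin of $X_{k-1}$ acts on the fiber $\mf t_k$ above it by a translation. Let $\mc D\subset\mf t_k$ be the set of these translations. By the inductive hypothesis, it suffices to prove that $\mc D=\mf t_k$.

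The set $\mc D$ is stable under sums and dilations, so it is a convex cone. It is invariant under $Q$, and $-\tau\mc D\subset\mc D$. It also has non-empty interior. Indeed, take $s_0$ in the interior of $\mc S$, and by induction take $s_1\in\mc S$ such that $s_1s_0$ fixes the origin of $X_{k-1}$. Then $\exp(y)s_1s_0\in\mc S$ for all small $y\in\mf t_k$. Consequently the closed cone $\mc D^*$ of linear forms that are non-negative on $\mc D$ contains no line.

Suppose that $\mc D\ne\mf t_k$, so that $\mc D^*\ne0$. By Lemma~\ref{lem:theta} and Proposition~\ref{prop:Q}, there is $q\in Q\cap(M\times A^f)$ such that the weights of $\mf a^f$ in $\mf t_k^*$ take distinct values on $\theta(q)$. Apply the powers of $q$ to a non-zero element of $\mc D^*$, normalize, and pass to a limit. We obtain a non-zero $\phi\in\mc D^*$ lying in a single weight space.

On this weight space $A^f$ acts by positive scalars. By Proposition~\ref{prop:Q}, the $M^0$-orbit of $\phi$ therefore lies in $\mc D^*$. Its average $\bar\phi$ is non-zero, because $\mc D^*$ contains no line. The form $\bar\phi$ factors through the equivariant projection onto the $M^0$-invariant vectors, and this projection commutes with $\tau$. By \eqref{eq:even}, $\bar\phi\circ\tau=\bar\phi$. Since $-\tau\mc D\subset\mc D$, it follows that $-\bar\phi\in\mc D^*$, a contradiction.
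\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Tech}]
For $x=\sum x_k\in\mf t$ put $|x|=\max_k\|x_k\|^{1/k}$, so that $|\delta_tx|=t|x|$. By Proposition~\ref{prop:trans}, each $x$ with $|x|=1$ is sent to $0$ by an element of $\mc S$. By continuity and compactness, there are a finite set $\mc Y\subset\mc C\setminus\{0\}$ and a number $\eps_1>0$ with the following property. Whenever $|x|=1$, there are $Y_1,\dots,Y_m\in\mc Y$ such that
\begin{equation}\label{eq:half}
|g_m\cdots g_1\,x|\le1/2
\end{equation}
for all $t\ge1/\eps_1$ and all $g_j\in N_t$ with $\|\log g_j-Y_j\|\le\eps_1$.

A product $\exp(Y_k'/k)\cdots\exp(Y_1'/k)$ in $N_t$ is the value at time $1$ of the path from the identity whose right logarithmic derivative takes the successive values $Y_1',\dots,Y_k'$. By Gronwall's inequality there is $\eps_2>0$, independent of $k$ and $t$, such that its logarithm is within $\eps_1$ of $Y\in\mc Y$ whenever all the $Y_j'$ are within $\eps_2$ of $Y$.

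Apply Lemma~\ref{lem:step}, with $\eps$ so small that $\eps\|Y\|<\eps_2/2$ for all $Y\in\mc Y$. Each $Y\in\mc Y$ is a limit of $t_n\alpha(\gamma_n)$ for a neutral sequence $(\gamma_n)$. Put $\gamma_Y=\gamma_n$ and $s_Y=t_n$, with $n$ so large that every $\gamma_Y$-step satisfies
\begin{equation*}
\|s_Y\alpha(v)-Y\|\le\eps_2/2.
\end{equation*}
This is possible because the constant $C$ of the lemma does not depend on $n$. The increments $v$ of these steps lie in a compact set. So for $k=\lfloor s_Yt\rfloor$ we have, uniformly in $v$,
\begin{equation*}
k\,\delta_t^{-1}\log v=s_Y\alpha(v)+O(1/t).
\end{equation*}
Hence there is $t_0\ge1/\eps_1$ such that the following holds for $t\ge t_0$ and $Y\in\mc Y$. Any $\lfloor s_Yt\rfloor$ consecutive $\gamma_Y$-steps multiply $u(\beta)$ on the left by an element whose image $g\in N_t$ satisfies $\|\log g-Y\|\le\eps_1$.

For $\beta\in\mc B$, let $x(\beta)\in\mf t$ be the point $u(\beta)\,o$. Suppose that $t=|x(\beta)|\ge t_0$. Apply \eqref{eq:half} to $\delta_t^{-1}x(\beta)$, and perform the steps corresponding to $Y_1,\dots,Y_m$. We reach $\beta'\in\mc B$ with $|x(\beta')|\le|x(\beta)|/2$. Thus, from any element of $\mc B$, finitely many steps lead to one with $|x|\le t_0$. Whenever we arrive at such an element, we perform one more step, of any kind, and start again.

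This produces an infinite succession of steps, containing infinitely many elements $\beta_n$ with $|x(\beta_n)|\le t_0$. By Lemma~\ref{lem:step}, $\beta_n^\pm$ and $l(\beta_n)$ are bounded, and $\kappa(\beta_n)\to0$. The points $p_n=(\beta_n^+)^{-1}o$ are bounded in $X$. Since $A^s$ is central in $Z$ and fixes $o$, so are the points
\begin{equation*}
\beta_np_n=\beta_n^-\,l(\beta_n)\,u(\beta_n)\,o.
\end{equation*}
Let $B$ be a compact set containing both sequences. Then $\beta_nB\cap B\ne\emptyset$. Finally, $\mf h^-$ has non-zero image in $\mf g'$, because $G'$ is not compact. Since $\kappa(\beta_n)\to0$ and the factors $\beta_n^\pm$ are bounded, the projections of the $\beta_n$ to $G'$ are unbounded.
\end{proof}

\end{document}
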